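# Learning log-concave densities and convex bodies: sharp minimax rates with dimension-free constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimax total variation risk of estimating a log-concave density on $\mathbb R^d$ from $n$ samples is of order $n^{-2/(d+4)}$, with universal constants, for all $n$ and $d$. For uniform distributions on convex bodies we obtain the optimal bound $Cn^{-2/(d+1)}$. At fixed small accuracy both problems therefore have sample complexity $2^{\Theta(d)}$. The previous upper bounds were $2^{O(d\log d)}$.

## 1. Introduction

Let $\mathcal F_d$ be the class of log-concave densities on $\mathbb R^d$, and let $\mathcal U_d$ be the subclass of uniform densities on convex bodies. For estimators based on $n$ independent samples, put
$$\mathcal R_n(\mathcal F)=\inf_{\hat f}\sup_{f\in\mathcal F}\mathbb E\,d_{TV}(\hat f,f).$$
Throughout, $c,C$ are positive constants, independent of $d$, that may change from line to line. The Euclidean unit ball is $B$, and $\|\cdot\|_L$ is the gauge of a convex body $L$.

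### Previous results

The rate $\mathcal R_n(\mathcal F_1)\asymp n^{-2/5}$ is classical [DL]. Diakonikolas, Kane and Stewart [DKS] showed that $O(d/\varepsilon)^{(d+5)/2}\log^2(1/\varepsilon)$ samples suffice for error $\varepsilon$. They conjectured the rate $n^{-2/(d+4)}$ for fixed $d$. Kur, Dagan and Rakhlin [KDR] proved, for $d\ge2$ and large $n$, that
$$c^d\,n^{-2/(d+4)}\le\mathcal R_n(\mathcal F_d)\le C_d\,(\log n)^{d(d+1)/(d+4)}\,n^{-2/(d+4)}.$$

For convex bodies, Goyal and Rademacher [GR] showed that $2^{\Omega(\sqrt d)}$ samples are necessary at fixed accuracy. This was improved in [KDR] to $\mathcal R_n(\mathcal U_d)\ge cn^{-2/(d+1)}$. The convex hull of the sample attains this exponent, but for a ball its asymptotic error is larger by a factor of order $d$ (see [KDR]).

Thus the exact rate for $\mathcal F_d$ was unknown for every $d\ge2$. For both classes, the sample complexity at fixed accuracy was known only to lie between $2^{\Omega(d)}$ and $2^{O(d\log d)}$. See [GHK] for a recent discussion of the problem for convex bodies.

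### New results

**Theorem 1.** For all $n,d\ge1$,
$$c\,n^{-2/(d+4)}\le\mathcal R_n(\mathcal F_d)\le C\,n^{-2/(d+4)}.$$

**Theorem 2.** For all $n\ge1$ and $d\ge2$, $\ \mathcal R_n(\mathcal U_d)\le Cn^{-2/(d+1)}$.

Theorem 2 matches the lower bound of [KDR] up to a universal factor. We make no claim of computational efficiency.

Both upper bounds follow from an entropy estimate. Call a density *nearly isotropic* if its mean lies in $B$ and its covariance lies between $I/2$ and $2I$.

**Theorem 3.** Let $d\ge1$, $0<\varepsilon\le1$ and $R\ge2$.

(a) The convex bodies in $\mathbb R^{d+1}$ that lie in $RB$ and contain a ball of radius $1/R$ can be split into at most $\exp\big((C/\varepsilon)^{d/2}\log^2R\big)$ classes, within each of which $|K\triangle K'|\le\varepsilon|K|$.

(b) The nearly isotropic members of $\mathcal F_d$ can be split into at most $\exp\big((C/\varepsilon)^{d/2}\big)$ classes of $L^1$-diameter at most $\varepsilon$.

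With dimension-dependent constants, (a) goes back to Bronshtein [Br]. The previous entropy bound in (b) was $C_d\,\varepsilon^{-d/2}\log^{d(d+1)/2}(1/\varepsilon)$ [KDR].

### The idea

Schuhmacher, Hüsler and Dümbgen [SHD] showed that weak convergence of log-concave laws implies convergence in total variation. Their mechanism (Lemmas 4.1 and 4.2 there) is that concavity along segments turns a large density value at one point into large mass on an intermediate set. A similar role is played here by the convexity inequality
$$0\le(1-\theta)W(x)+\theta W(y)-W(x+\theta(y-x))\le\theta D_W(y,x),\qquad 0\le\theta\le1, \tag{1}$$
where $W$ is smooth and convex and $D_W(y,x)=W(y)-W(x)-\nabla W(x)\cdot(y-x)$.

To avoid dimensional losses, we choose the segments by a diffusion attached to the moment map, followed by optimal transport. The diffusion gives an entropy bound for convex functions under a *fixed* log-concave measure (Sections 2–3). This does not suffice, because $e^{-W}$ might carry its mass on a rare set where $W$ is unusually low. Inequality (1) converts rare deep dips into common shallow ones, which the fixed-measure bound excludes (Section 4).

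In covering statements, replacing $\varepsilon$ by $C\varepsilon$ only changes constants. We do so without comment.

## 2. The moment-map diffusion

Fix $A\ge1$. Constants may now depend on $A$, which will ultimately be universal. Let $\Omega\subset\sqrt d\,B$ be an open, symmetric, convex set with $|\Omega|\ge e^{-Ad}$, and write $\|\cdot\|=\|\cdot\|_\Omega$.

A *potential* is a function $W=w+|x|^2/2$, where $w:\mathbb R^d\to\mathbb R$ is convex and $Ad$-Lipschitz for $\|\cdot\|$. Put
$$Z_W=\int_\Omega e^{-W},\qquad \mu_W=Z_W^{-1}e^{-W}1_\Omega\,dx.$$
The oscillation of $W$ on $\Omega$ is at most $Cd$, so the density of $\mu_W$ lies between $C^{-d}$ and $C^d$ there. If $W$ is smooth, then $|\nabla W(x)\cdot v|\le Cd$ for $x\in\Omega$ and $v\in2\Omega$.

Sections 2–4 prove the following model case.

**Proposition 4.** A family of potentials that agree outside $\Omega/3$ can be split into at most $\exp((C/\varepsilon)^{d/2})$ classes, within each of which $\int_\Omega|e^{-W}-e^{-W'}|\le\varepsilon Z_W$.

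Let $\mu=e^{-\rho}1_\Omega dx$ be the measure of a smooth potential, with barycenter $\bar x$. We use the following facts from Klartag [K, Section 1 and Theorem 1.1], which build on work of Wang–Zhu, Donaldson, Berman–Berndtsson and Cordero-Erausquin–Klartag.

There is a smooth convex $\varphi$ on $\mathbb R^d$ with bounded, positive definite Hessian $\tau$, such that $\xi\mapsto x=\bar x+\nabla\varphi(\xi)$ is a diffeomorphism onto $\Omega$ that pushes $\nu=e^{-\varphi}d\xi$ to $\mu$. Thus
$$\log\det\tau=-\varphi+\rho(x). \tag{2}$$
Regard $\tau$ as a function of $x$. The operator
$$\mathcal Lg=\operatorname{tr}(\tau\nabla^2g)-(x-\bar x)\cdot\nabla g$$
generates a non-exploding, $\mu$-reversible diffusion $X_t$ on $\Omega$. Its semigroup is $P_t$. Its Dirichlet form is $\mathcal E(g)=\int\tau\nabla g\cdot\nabla g\,d\mu$, with core $C_c^\infty(\Omega)$. We write $\mathbb E_x$ for the process started at $x$, and $\mathbb P,\mathbb E$ for the stationary process.

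The next computation follows Kolesnikov and Klartag. For the bound $\tau\le I$ see also [F].

**Lemma 5.** We have $\tau\le I$. Moreover, if $\sigma_t=e^t(\tau(X_t)\theta\cdot\theta)^{1/2}$ with $\theta\in\mathbb R^d$, then $\sigma_t^p$ is a submartingale for every $p>0$.

*Proof.* Assume $|\theta|=1$. In the coordinates $\xi$ we have $\mathcal L=(\tau^{-1})_{ij}\partial_i\partial_j-\rho_j(x)\partial_j$. Put $\gamma=\partial_\theta^2\varphi$ and $\Xi=\tau^{-1/2}(\partial_\theta\tau)\tau^{-1/2}$. Differentiating (2) twice gives
$$\mathcal L\gamma=-\gamma+\|\Xi\|_{HS}^2+\nabla^2\rho(\tau\theta,\tau\theta).$$
Also $\tau^{-1}\nabla_\xi\gamma\cdot\nabla_\xi\gamma=|\Xi\tau^{1/2}\theta|^2\le\gamma\|\Xi\|_{HS}^2$. Hence $\mathcal L\log\gamma\ge-1$, and so $\mathcal L\gamma^p\ge-p\gamma^p$. Since $\gamma$ is bounded, the submartingale claim follows.

As $\nabla^2\rho\ge I$, we also have $\mathcal L\gamma\ge\gamma^2-\gamma$. The bounded continuous function $m(t)=\mathbb E_x\gamma(X_t)$ therefore satisfies $m(t)-m(s)\ge\int_s^t(m^2-m)$. This forces $m(0)\le1$. ∎

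**Lemma 6.** Let $W_1,W_2$ be smooth potentials, $u=W_1-W_2$ and $U=W_1+W_2$. There is $H\ge0$ with $\int H\,d\mu\le Cd$ such that $\kappa_t=\int_0^tP_rH\,dr$ satisfies, for $0<2s\le t\le1$,
$$\mathbb E_xD_U(X_t,x)\le\kappa_t(x), \tag{3}$$
$$\mathbb E_x|u(X_s)-u(x)|\le C\sqrt{s/t}\;\mathbb E_x\big(u(x)-u(X_t)\big)_++C\kappa_t(x). \tag{4}$$

*Proof.* Take $H=\operatorname{tr}(\tau\nabla^2U)+C_0d$. Itô's formula and stationarity give $\int\mathcal LU\,d\mu=0$, so $\int H\,d\mu\le Cd$. Itô's formula also gives
$$\mathbb E_xD_U(X_t,x)=\int_0^tP_r\operatorname{tr}(\tau\nabla^2U)(x)\,dr+O(d\,t).$$
Let $\theta=\nabla u(x)$. The martingale $M_t=e^t\theta\cdot(X_t-\bar x)-\theta\cdot(x-\bar x)$ has quadratic variation $2\int_0^t\sigma_r^2dr$, and
$$|u(X_t)-u(x)-M_t|\le D_U(X_t,x)+Cd\,t.$$
For large $C_0$ we obtain (3) and
$$\mathbb E_x|u(X_t)-u(x)-M_t|\le\kappa_t(x). \tag{5}$$

The Burkholder–Davis–Gundy (BDG) inequality, and Doob's $L^2$ inequality for $\sigma^{1/2}$, give $\mathbb E_x|M_s|\le C\sqrt s\,\mathbb E_x\sigma_s$. Let $\mathbb E^s$ denote conditional expectation given the path up to time $s$. By Lemma 5, Jensen's inequality, BDG and Doob's weak $L^1$ inequality,
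$$(t-s)^{1/4}\sigma_s^{1/2}\le\mathbb E^s\Big(\int_s^t\sigma_r^2dr\Big)^{1/4}\le C\,\mathbb E^s\sup_{s\le r\le t}|M_r-M_s|^{1/2}\le C\big(\mathbb E^s|M_t-M_s|\big)^{1/2}.$$
Squaring and taking expectations, we conclude that
$$\mathbb E_x|M_s|\le C\sqrt{s/t}\;\mathbb E_x|M_t|=2C\sqrt{s/t}\;\mathbb E_x(M_t)_-.$$
Now (4) follows from (5) at times $s$ and $t$. ∎

**Lemma 7.** For every sufficiently large constant $R$ there is a set $\Omega_R\supset\Omega/2$ with $\mu(\Omega\setminus\Omega_R)\le2^de^{-Rd/2}$ and the following property. For each $\lambda\ge d$ there is an operator $T$ on $L^2(\mu)$ with $\|T\|\le1$, $\|T\|_{HS}^2\le(C_R\lambda/d)^{d/2}$ and
$$\|1_{\Omega_R}g-Tg\|_2^2\le\lambda^{-1}\big(\mathcal E(g)+\tfrac d2\|g\|_2^2\big). \tag{6}$$

*Proof.* First translate $\varphi$ so that $\nu$ is centered. The functional Santaló inequality [AKM] then says that $\int e^{-\varphi^*}\le(2\pi)^d$, where $*$ is the Legendre transform. Since $\int\xi\cdot\nabla\varphi\,d\nu=d$, we have $\int\varphi^*(x-\bar x)\,d\mu\le d-\min\varphi$. Jensen's inequality gives $(2\pi)^d\ge C^{-d}e^{\min\varphi-d}$, so $\min\varphi\le Cd$.

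Now translate so that the minimum is at $0$, and let $\psi=\varphi-\varphi(0)$. Let $\Omega_R$ be the image of $\{\psi\le Rd\}$. Then $|\{\psi\le Rd\}|\le e^{Rd+\varphi(0)}\le C_R^d$. Since $\psi(\xi)/2\ge\psi(\xi/2)$, Markov's inequality gives
$$\nu(\psi\ge t)\le2^de^{-t/2}. \tag{7}$$

To see that $\Omega/2\subset\Omega_R$, suppose that $z_0=\nabla\psi(\xi_0)$ and $\bar x+z_0\in\Omega/2$. We have $\psi^*\ge0$ and $\int\psi^*(x-\bar x)\,d\mu\le d$. By Grünbaum's inequality, every halfspace containing $\bar x$ has $\mu$-measure at least $1/e$. Hence the points $z\in\Omega-\bar x$ with $\psi^*(z)\le4d$ and $z\cdot\xi_0\ge0$ fill a volume of at least $C^{-d}$.

For each such $z$, the point $z_0+(z_0+z)/10$ lies in $\Omega-\bar x$, so it equals $\nabla\psi(\xi_1)$ for some $\xi_1$. Monotonicity gives $(z_0+z)\cdot(\xi_1-\xi_0)\ge0$. Therefore
$$\psi(\xi_1)\ge\psi(\xi_0)+z_0\cdot(\xi_1-\xi_0)\ge\psi(\xi_0)-z\cdot\xi_1\ge\psi(\xi_0)-4d-\psi(\xi_1).$$
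Thus $\nu(\psi\ge\psi(\xi_0)/2-2d)\ge C^{-d}$, and (7) yields $\psi(\xi_0)\le Cd$.

Finally, the map $g\mapsto\tilde g=g(x(\xi))e^{-\varphi(\xi)/2}$ is unitary onto $L^2(d\xi)$. For $g\in C_c^\infty(\Omega)$, integration by parts and $\tau\le I$ give
$$\int|\nabla\tilde g|^2d\xi=\int\Big(|\tau\nabla_xg|^2+\big(\tfrac12\Delta\varphi-\tfrac14|\nabla\varphi|^2\big)g^2\Big)d\nu\le\mathcal E(g)+\tfrac d2\|g\|_2^2.$$
Let $T$ correspond to $1_{\{\psi\le Rd\}}\Pi$, where $\Pi$ is the Fourier projection onto frequencies in $\sqrt\lambda B$. Plancherel's theorem gives (6), which extends to the form domain. Also
$$\|T\|_{HS}^2=(2\pi)^{-d}\,|\{\psi\le Rd\}|\,|\sqrt\lambda B|\le(C_R\lambda/d)^{d/2}.\qquad∎$$

For $0<\alpha\le1$, at most $16\|T\|_{HS}^2/\alpha^2$ singular values of $T$ exceed $\alpha/4$. A volumetric bound in their span shows that
$$T(\text{unit ball})\text{ is covered by }\exp\big(C\|T\|_{HS}^2/\alpha^3\big)\text{ sets of diameter at most }\alpha. \tag{8}$$

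## 3. Entropy under a fixed measure

Call a family of smooth potentials *pinned* if its members agree outside $\Omega/2$.

**Proposition 8.** Let $\mu$ be the measure of a smooth potential and let $0<\delta\le1$. Every pinned family can be split into at most $\exp((C/\delta)^{d/2})$ classes of $L^1(\mu)$-diameter at most $\delta$.

*Proof.* Consider a subfamily of diameter at most $a$, and fix a member $W_0$. For each member $W$ put $u=W-W_0$ and $v=\operatorname{sgn}(u)\sqrt{|u|}$, so that $\|v\|_2^2\le a$. For a small constant $\beta$, set
$$t=\beta\min(a,1)/d,\qquad s=\beta^2t,\qquad\lambda=1/(\beta s).$$
Integrating (4) gives $\mathbb E|u(X_s)-u(X_0)|\le C\beta a$. Since $|v(x)-v(y)|^2\le2|u(x)-u(y)|$,
$$\|v-P_sv\|_2^2\le\langle v,v-P_sv\rangle=\tfrac12\mathbb E|v(X_s)-v(X_0)|^2\le C\beta a.$$
The spectral theorem gives $\mathcal E(P_sv)\le a/s$. As $v$ vanishes outside $\Omega_R$, (6) yields $\|v-TP_sv\|_2\le C\sqrt{\beta a}$.

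By (8), the functions $v$ split into $\exp((C_\beta/\min(a,1))^{d/2})$ classes of $L^2$-diameter at most $C\sqrt{\beta a}$. Within a class,
$$\|u-u'\|_1\le(\|v\|_2+\|v'\|_2)\|v-v'\|_2\le C\sqrt\beta\,a\le a/2$$
once $\beta$ is small enough.

The whole family has diameter at most $Cd$. Halve the diameter repeatedly until it is at most $\delta$. The logarithms of the numbers of classes sum to at most $(C/\delta)^{d/2}$. ∎

## 4. From a fixed measure to total variation

We need McCann's displacement interpolation [Mc], along the generalized geodesics of Ambrosio, Gigli and Savaré.

**Lemma 9.** Let $\mu$ be as above, let $U$ be a sum of two smooth potentials, and let $k\ge2$. Let $\pi$ be a finite measure on pairs $(x,y)$, with first marginal at most $2\mu$ and second marginal at most $e^k\mu$. Then there is $\pi'$ with the same marginals such that
$$\int D_U(y,x)\,d\pi'\le\int D_U(y,x)\,d\pi,$$
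and the image of $\pi'$ under $z=x+(y-x)/k$ is at most $2e\mu$.

*Proof.* Let $q$ be the density of the image of the first marginal under $\nabla U$. Let $\nabla\Psi$ be the Brenier map from $q$ to the second marginal. Define $\pi'$ as the image of $q$ under $(\nabla U^*,\nabla\Psi)$. Since $D_U(y,x)=U(y)+U^*(p)-p\cdot y$ for $p=\nabla U(x)$, this coupling minimizes the cost.

With $\theta=1/k$, we have $z=\nabla((1-\theta)U^*+\theta\Psi)(p)$. This map has a Lipschitz inverse on bounded sets, so the image measure has a density. By the change of variables theorem for gradients of convex functions [Mc], and concavity of $\log\det$, that density is almost everywhere
$$\frac{q}{\det((1-\theta)\nabla^2U^*+\theta\nabla^2\Psi)}\le\Big(\frac q{\det\nabla^2U^*}\Big)^{1-\theta}\Big(\frac q{\det\nabla^2\Psi}\Big)^\theta.$$
The right side is at most $(2e^{-\rho(x)})^{1-\theta}(e^ke^{-\rho(y)})^\theta\le2e\,e^{-\rho(z)}$. ∎

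**Proposition 10.** There are constants $\delta_0,C_1>0$ with the following property. Let $\delta_0d^{-2}\le\delta\le\delta_0$. Let $S_0$ be a finite pinned family with $1\le Z_W\le2$, whose distinct members satisfy $\int_\Omega|e^{-W}-e^{-W'}|\ge5C_1\delta$. Then $\log|S_0|\le(C/\delta)^{d/2}$.

*Proof.* Choose an integer $J\le Cd$ with $|W|\le J/2$ on $\Omega$ for all $W\in S_0$, and put $k_*=\lceil4J+\log(1/\delta)\rceil$. By taking $\delta_0$ small we can make $k_*\delta/d$ smaller than any prescribed constant, uniformly in $d$. The required constant, in Step 4, depends only on Lemma 6. Once $\delta_0$ is fixed, $k_*\le Cd$ and $\delta\ge C^{-d}$.

**Step 1: a stable subfamily.** This step is an energy-increment argument, as in weak regularity lemmas. Represent $W$ by the function $e_W(x,t)=1_{\{W(x)\le t\}}$ in $L^2(\Omega\times[-J,J])$. For nonempty $S\subset S_0$, let $\operatorname{Var}(S)\le C^d$ be the variance of $e_W$ when $W$ is uniform on $S$.

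Put $\eta=(\delta/C_2)^{d/2}$ for a large constant $C_2$. Choose $S$ to minimize $\operatorname{Var}(S)-\eta\log|S|$. We will show that $|S|=1$. Comparison with $S_0$ then gives $\log|S_0|\le C^d/\eta$, as required.

Write $\mathbf E,\mathbf P$ for averaging over $W\in S$. If $S$ is split into $M$ classes $S_i$ with proportions $p_i$, minimality gives
$$\operatorname{Var}(S)-\sum_ip_i\operatorname{Var}(S_i)\le\eta\sum_ip_i\log(1/p_i)\le\eta\log M.$$
The left side is the variance of the class means. Suppose that $F$ is a $\Lambda$-Lipschitz affine map into a normed space, and that each class has an image of diameter at most $\alpha$. Then
$$\big(\mathbf E\|F(e_W)-\mathbf EF(e_W)\|^2\big)^{1/2}\le\alpha+\Lambda\sqrt{\eta\log M}. \tag{9}$$
We use (9) only with $\alpha\ge C^{-d}$, $\Lambda\le C^d$ and $\log M\le(C/\delta)^{d/2}$, where $C$ does not depend on $C_2$. We fix $C_2$ so large that the right side is then at most $2\alpha$.

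Put
$$V=\mathbf EW,\qquad a_W=V-W,\qquad p_r(x)=\mathbf P(a_W(x)\ge r).$$
Then $V$ is a smooth potential, $Z_V\le2$ and $|a_W|\le J$. Since $W$ is an affine function of $e_W$, Proposition 8 and (9) give
$$\mathbf E\|a_W\|_{L^1(\mu)}\le2\delta\quad\text{for the measure $\mu$ of every smooth potential.} \tag{10}$$

**Step 2: deep dips force shallow dips.** Fix a smooth potential $W'$, let $U=V+W'$, and use the diffusion of $\mu=\mu_{W'}$. Let $r\ge1$, $2\le k\le k_*$ and $s=k\delta/d$. Suppose that Borel sets $G^0,G,N\subset\Omega$ satisfy:

- $G\subset\{p_r\ge e^{-k}\}$ and $G^0\subset N$;
- $x+(y-x)/k\in N$ whenever $x\in G^0$, $y\in G$ and $D_U(y,x)\le r/4$.

We claim that
$$\mathbb P\big(X_0\in G^0,\ X_s\in G,\ D_U(X_s,X_0)\le\tfrac r8\big)\le C\,\mathbf E\mu\big(N\cap\{|a_W|\ge\tfrac r{8k}\}\big)+\frac{\mu(G)}{12}+\frac{C\delta}d. \tag{11}$$

Let $\chi$ equal $0$ below $r/2$, equal $1$ above $r$, and be linear in between. Define
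$$h_W=1_G\,\frac{\chi(a_W)}{\mathbf E\chi(a_W)},\qquad g_W=h_W-1_G.$$
Then $0\le h_W\le e^k$, $\mathbf Eg_W=0$ and $\mathbf E\|g_W\|_2^2\le e^k\mu(G)$. The identity
$$\chi(a_W(x))=\chi(V(x)-J)+\int_{-J}^Je_W(x,t)\,\chi'(V(x)-t)\,dt$$
shows that $g_W\in L^2(\mu)$ is a $C^d$-Lipschitz affine function of $e_W$.

Apply Lemma 7 with $\lambda=20d/\delta$ and a constant $R$ so large that $e^{2k_*}\mu(\Omega\setminus\Omega_R)\le\delta/d$. We have $|P_tg_W|\le e^{k_*}\le C^d$. Hence (8) and (9) give $\mathbf E\|TP_tg_W\|_2^2\le\delta/d$ for every $t\ge0$.

Let $m(t)=\mathbf E\|P_tg_W\|_2^2$, so that $m'(t)=-2\mathbf E\,\mathcal E(P_tg_W)$ for $t>0$. By (6),
$$m\le3\delta/d+(-m'+d\cdot m)/\lambda.$$
Thus $m'\le-\frac\lambda2(m-6\delta/d)$, and
$$m(s)\le e^{-9k}\mu(G)+6\delta/d. \tag{12}$$

Put $\vartheta=r/(8k)$. Restrict the law of $(X_0,X_s)$ to the event in (11), and weight it by $h_W(y)$. The average mass of this measure is the left side of (11). Its marginals are at most $(1+P_sg_W)\mu$ and $e^k\mu$.

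Delete the pairs with $P_sg_W(x)>1$. This loses mass at most $2\|P_sg_W\|_2^2$ and makes the first marginal at most $2\mu$. Next delete the pairs with $|a_W(x)|\ge\vartheta$, losing at most $2\mu(N\cap\{|a_W|\ge\vartheta\})$. Apply Lemma 9 to what remains.

Under the new coupling, almost every pair has $x\in G^0$, $y\in G$, $a_W(x)>-\vartheta$ and $a_W(y)\ge r/2$. By Markov's inequality, at least half the mass has $D_U(y,x)\le r/4$. For these pairs $z=x+(y-x)/k$ lies in $N$, and (1) gives
$$a_W(z)\ge\Big(1-\frac1k\Big)a_W(x)+\frac{a_W(y)-D_V(y,x)}k\ge\vartheta.$$
The remaining mass is therefore at most $4e\,\mu(N\cap\{a_W\ge\vartheta\})$. Adding the deleted masses, averaging over $W$ and using (12) proves (11).

**Step 3: very rare dips.** Take $W'=V$, $G^0=N=\Omega$ and $G=\{p_r\ge e^{-k}\}$. By (3), the left side of (11) is at least $\mu_V(G)-C\delta k$. Using (10), we get
$$\mu_V(p_r\ge e^{-k})\le C\delta k\qquad(r\ge1,\ 2\le k\le k_*).$$
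Hence, for integers $2\le j\le J$,
$$\int_\Omega e^{-V}p_{j/2}\,1_{\{p_{j/2}<e^{-4j}\}}\le C\delta\sum_{k=4j}^{k_*-1}(k+1)e^{-k}+2e^{-k_*}\le C\delta je^{-4j}. \tag{13}$$

**Step 4: the remaining dips.** Fix $W'\in S$, and put $\mu=\mu_{W'}$ and $b=V-W'$. Apply Lemma 6 to the pair $V,W'$. By the maximal ergodic theorem, for any constant $c_1>0$ the set
$$E=\Big\{\sup_{0<t\le1}\kappa_t/t>c_1d/\delta\Big\}$$
has $\mu(E)\le C\delta/c_1$.

For each $j\in\{2,4,8,\dots\}$ with $j\le J$, take $r=j/2$, $k=4j$, $s=k\delta/d$, and
$$G_j^0=\{j\le b<2j\},\qquad N_j=\{j/4\le b\le4j\}.$$
Split $\{j/2\le b\le3j\}$ into the set $G_j$, where $p_{j/2}\ge e^{-4j}$, and the rest, $Y_j$. The sets $G_j^0,G_j,N_j$ satisfy the hypotheses of Step 2: by (1), $b(x+(y-x)/k)$ is within $D_U(y,x)\le j/8$ of a convex combination of $b(x)$ and $b(y)$.

Let $t=qs$ for a large constant $q$. Our choice of $\delta_0$ ensures that $t\le1$. Suppose that $x\in G_j^0\setminus E$ and $P_tb_-(x)\le j$. Then (4) and (3) give
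$$\mathbb E_x|b(X_s)-b(x)|\le Cq^{-1/2}j+Cqc_1j\le j/8,\qquad\mathbb E_xD_U(X_s,x)\le4c_1j\le j/64,$$
on choosing first $q$ and then $c_1$. From such an $x$, with probability at least $1/2$ we have both $X_s\in G_j\cup Y_j$ and $D_U(X_s,x)\le r/8$. So (11) yields
$$\tfrac12\Big(\mu(G_j^0\setminus E)-\frac{\|b_-\|_{L^1(\mu)}}j\Big)-\mu(Y_j)\le C\,\mathbf E\mu\big(N_j\cap\{|a_W|\ge\tfrac1{64}\}\big)+\frac{\mu(G_j)}{12}+\frac{C\delta}d.$$

The sets $G_j^0$ partition $\{b\ge2\}$. The sets $G_j$ lie in $\{b\ge1\}$ and overlap at most three times. The sets $N_j$ overlap at most five times. Summing over $j$, using (10) and rearranging, we obtain
$$\mu(b\ge2)\le C\Big(\delta+\|b_-\|_{L^1(\mu)}+\mu(1\le b<2)+\sum_j\mu(Y_j)\Big).$$

Now average over $W'\in S$. The density of $\mu$ is at most $e^be^{-V}$. So the second and third terms together are at most $e^2\int_\Omega|b|e^{-V}$, whose average is at most $C\delta$ by (10). By (13), the average of $\mu(Y_j)$ is at most $e^{3j}\cdot C\delta je^{-4j}$, which is summable in $j$. Thus $\mathbf E\mu_W(a_W\ge2)\le C\delta$, and
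$$\mathbf E\int_\Omega|e^{-W}-e^{-V}|\le e^2\,\mathbf E\int_\Omega|a_W|e^{-V}+2\,\mathbf E\mu_W(a_W\ge2)\le C_1\delta.$$
This defines $C_1$. The separation hypothesis has not been used so far.

Two independent uniform members of $S$ are therefore at average distance at most $2C_1\delta$. If $|S|\ge2$, separation makes this average at least $5C_1\delta/2$. Hence $|S|=1$. ∎

*Proof of Proposition 4.* Mollify with a fixed kernel of very small support. This changes the potentials uniformly by at most $\varepsilon$ and makes the family pinned. We may assume $\varepsilon\le\delta_0$.

Suppose that $\varepsilon\ge\delta_0d^{-2}$. Split the family into $Cd$ classes on which $Z_W$ varies by a factor of at most $2$. In each class, add a common constant so that $1\le Z_W\le2$. Proposition 10 with $\delta=\varepsilon$ bounds the size of a maximal $5C_1\varepsilon$-separated set, which gives the claim.

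Suppose that $\varepsilon<\delta_0d^{-2}$. Rounding values on a $c/d$-net of $(\Omega,\|\cdot\|)$ splits the family into $\exp((Cd)^d)\le\exp((C'/\varepsilon)^{d/2})$ classes of sup-norm diameter at most $1$. In each class pick $W_0$, and apply Proposition 8 with $\mu=\mu_{W_0}$ and $\delta=\varepsilon$. The claim follows from $|e^{-W}-e^{-W'}|\le e^{1-W_0}|W-W'|$. ∎

## 5. Proof of Theorem 3

We first remove the normalizations imposed in Section 2.

**Proposition 11.** Let $L\subset\mathbb R^d$ be a symmetric convex body, let $Q$ be a Borel set covered by $e^{Ad}$ translates of $L$, and let $R\ge2$. Consider the convex functions $w$ on $\mathbb R^d$ that are $Ad$-Lipschitz for $\|\cdot\|_L$ and satisfy $|w|\le R$ on $Q$. They can be split into at most $\exp((C/\varepsilon)^{d/2}\log R)$ classes, within each of which
$$\int_Q|e^{-w}-e^{-w'}|\le\varepsilon\int_{\mathbb R^d}e^{-w}.$$

*Proof.* By Milman's theorem [Mi], there is a centered ellipsoid $E$ with $|E|=|L|$ and $|L\cap E|\ge c^d|L|$. After a linear change of variables, $E=\sqrt dB$. Take $\Omega=\operatorname{int}(L\cap E)$. Then $|\Omega|\ge c^d$, and a packing argument covers $Q$ by $C^d$ translates of $\Omega$.

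Let $\omega(x)=\exp(-|x|^2/2-12d\|x\|)$ and $Z=\int\omega$. Put $\omega_0=\omega1_{\Omega/6}$ and $\omega_1=\omega1_\Omega$. Integration by parts gives $\int(|x|^2+12d\|x\|)\omega=dZ$, so $\int\omega_0\ge Z/2$.

There are $\alpha>0$ and $C^d$ points $z_i\in Q'=Q+2\Omega$ such that
$$\alpha\sum_i\omega_0(x-z_i)\ge1\ \text{ on }Q,\qquad\alpha\sum_i\omega_1(x-z_i)\le C\ \text{ on }\mathbb R^d. \tag{14}$$
To see this, let $\omega^-(x)$ be the infimum of $\omega_0$, and $\omega^+(x)$ the supremum of $\omega_1$, over $x+\Omega/(12d)$. Then $\omega^+\le C\omega$, and $\omega^-\ge c\omega$ on $(1-\frac1{2d})\Omega/6$. Since $\omega$ decreases along rays, both integrals are comparable to $Z$. Choose the $z_i$ independently and uniformly in $Q'$. The mean of $\omega^-(x-z_i)$ is at least $cZ/|Q'|\ge C^{-d}$ for $x\in Q$. The mean of $\omega^+(x-z_i)$ is always at most $CZ/|Q'|$. Hoeffding's inequality, with a union bound over $1/(12d)$-nets of $Q$ and $Q+3\Omega$ of size $(Cd)^d$, gives (14).

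For each $i$, record the integer $\lfloor w(z_i)\rfloor$, whose absolute value is at most $R+Cd$. Set
$$W_i(x)=\tfrac12|x|^2+12d\|x\|+\max\Big\{w(z_i+x)-\lfloor w(z_i)\rfloor,\ 24Ad\big(\|x\|-\tfrac14\big)\Big\}.$$
The maximum equals its first entry on $\Omega/6$ and its second entry outside $\Omega/3$. So Proposition 4 applies, with a larger $A$. Within each resulting class,
$$\int\omega_0(x-z_i)|e^{-w}-e^{-w'}|\,dx\le\varepsilon\int\omega_1(x-z_i)e^{-w}\,dx.$$
Take the common refinement over all $i$ and sum, using (14). ∎

### Convex bodies

Put $m=d+1$.

*Coarse classification.* Since $\int_K|K\cap(2z-K)|\,dz=2^{-m}|K|^2$, there is $z_0\in K$ such that $L_0=(K-z_0)\cap(z_0-K)$ has volume at least $2^{-m}|K|$. As $L_0\subset RB$, comparing its volume with that of a slab shows that $L_0\supset rB$, where $r=(2R)^{-2m}$. By packing, $K$ is covered by $34^m$ translates of $L_0/8$ centered in $K$.

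Take a $1/8$-net of $L_0/2$ in the norm of $L_0$, with at most $9^m$ points. Round this net, the covering centers and $z_0$ to the grid $\frac r{8\sqrt m}\mathbb Z^m$. The symmetric convex hull $L$ of the rounded net satisfies $L_0/4\subset L\subset5L_0/8$. The rounded center $z$ and covering centers $x_l$ satisfy
$$z+L\subset K\subset\bigcup_l(x_l+L).$$
There are at most $\exp(C^m\log R)$ possible data $(z,L,(x_l))$. Fix these data and translate so that $z=0$. The gauge $g=\|\cdot\|_K$ is then $1$-Lipschitz for $\|\cdot\|_L$.

*Passing to hyperplanes.* For $\ell\in\{\pm1\}^m$ let $H=\{\ell\cdot x=1\}$ and $H^0=H\cap[-1,1]^m$. Every $x$ satisfies $\ell\cdot x\ge\|x\|_\infty$ for at least a quarter of the vectors $\ell$. With Lebesgue measure on $H$ suitably normalized, integration along rays therefore gives
$$|K\triangle K'|\le4\cdot2^{-m}\sum_\ell\int_{H^0}|g^{-m}-g'^{-m}|,\qquad\int_Hg^{-m}\le|K|. \tag{15}$$
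On $H^0$ the gauges lie in $[1/R_1,R_1]$, where $R_1=4\sqrt m/r$.

Let $t_i=e^{i/\sqrt m}$ and $F_i(\gamma)=t_i^me^{-m(t_i\gamma-1)}$ for $i\in\mathbb Z$. With $\sigma=\log(t_i\gamma)$, we have $F_i(\gamma)=\gamma^{-m}e^{-m(e^\sigma-1-\sigma)}$. It follows that
$$\sum_iF_i(\gamma)\le C\gamma^{-m},\qquad|F_i'(\gamma)|\ge cm\gamma^{-m-1}\ \text{ on }(1/t_{i+1},1/t_i].$$
At most $Cm^{3/2}\log R$ of these intervals meet $[1/R_1,R_1]$. Summing over those indices, we get on $H^0$
$$|g^{-m}-g'^{-m}|\le C\sum_i|F_i(g)-F_i(g')|\,1_{\{\min(g,g')\le1/t_i\}}. \tag{16}$$

The $i$th indicator vanishes outside $Q_i=H^0\cap t_i^{-1}\bigcup_l(x_l+L)$. This set is covered by $34^m$ translates of $L_i=(2t_i^{-1}L)\cap\ell^\perp$. The convex function $w=m(t_ig-1)$ on $H\cong\mathbb R^d$ is $2m$-Lipschitz for $\|\cdot\|_{L_i}$, and it is bounded by $CmR_1^2$ on $Q_i$.

Apply Proposition 11 for every $\ell$ and $i$, and take the common refinement. There are at most $\exp((C/\varepsilon)^{d/2}\log^2R)$ classes. Within each, (16) gives
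$$\int_{H^0}|g^{-m}-g'^{-m}|\le C\varepsilon\sum_i\int_HF_i(g)\le C\varepsilon|K|.$$
By (15), this proves (a). ∎

### Densities

An isotropic log-concave density is at least $2^{-8d}$ on $B/9$ and at most $2^{8d}d^{d/2}$ everywhere [LV, Theorem 5.14]. So, with $h=\lceil Cd^2\rceil$, every nearly isotropic $f\in\mathcal F_d$ satisfies $f\le e^h$, and $f\ge e^{-h}$ on a ball of radius $1/13$ centered in $B$.

Take $f$ upper semicontinuous, and let $E\subset\mathbb R^m$ be the epigraph of $-\log f$, so that $\int_Ee^{-t}\,dx\,dt=1$. Record the integer $t_0=\lceil\min(-\log f)\rceil\in[-h,h]$. For $i\ge1$ let
$$K_i=E\cap\{t\le t_0+i\},\qquad v_i=e^{-t_0-i}|K_i|.$$
For two densities with the same $t_0$,
$$\|f-f'\|_1=\int_{E\triangle E'}e^{-t}\le e^2\sum_{i\ge1}e^{-t_0-i}|K_i\triangle K_i'|,\qquad\sum_iv_i\le2. \tag{17}$$

The set $E\cap\{t\le h+1\}$ has volume at most $e^{h+1}$ and contains a ball of radius $1/13$ within distance $Cd^2$ of the origin. By convexity it lies in $e^{Cd^2}B$. Homotheties centered at a lowest point of $E$ now show that $K_i$ satisfies the hypothesis of (a) with $R_i=ie^{Cd^2}$, and that $|K_i|\le i^m|K_1|$. In particular, $v_i\le e^{-i/2}$ for $i\ge i_0=\lceil Cd^2\rceil$.

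Put $\varepsilon_i=\varepsilon$ for $i<i_0$ and $\varepsilon_i=\varepsilon e^{i/4}$ for $i\ge i_0$. Whenever $\varepsilon_i\le1$, classify $K_i$ by (a) at accuracy $\varepsilon_i$. Each other index contributes at most $2e^{-i/2}\le2\varepsilon e^{-i/4}$ to the first sum in (17). The common refinement therefore has classes of diameter at most $C\varepsilon$. The logarithm of their number is at most
$$\log(2h+1)+\sum_i(C/\varepsilon_i)^{d/2}\log^2R_i\le(C'/\varepsilon)^{d/2}.$$
This proves (b). ∎

## 6. Proofs of Theorems 1 and 2

### Upper bounds

If $n<100^d$, both rates are bounded below by a constant and there is nothing to prove. Otherwise, use half the sample to compute the empirical mean and covariance, and standardize the other half with them.

The coordinates of an isotropic log-concave vector have universally bounded fourth moments. By Chebyshev's inequality, the standardized density is nearly isotropic except with probability $Cd^2/n\le C'n^{-2/3}$. This is within both claimed rates. Total variation is affine invariant, so we may assume that $f$ is nearly isotropic.

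Given densities $f_1,\dots,f_N$, we use two standard selection results. The minimum-distance estimator [DL, Chapter 6] satisfies
$$\mathbb E\|\hat f-f\|_1\le3\min_i\|f_i-f\|_1+C\sqrt{\log(2N)/n}.$$
Birgé's estimator [Bi] selects one of the $f_i$ and satisfies
$$\mathbb E\,d_H^2(\hat f,f)\le C\min_id_H^2(f_i,f)+C\log(2N)/n,$$
where $d_H^2(f,g)=1-\int\sqrt{fg}$.

For Theorem 1, apply the first result to representatives of the classes in Theorem 3(b), with $\varepsilon$ a large constant multiple of $n^{-2/(d+4)}$. (If this exceeds $1$, the bound is trivial.) Then $\log N\le n^{d/(d+4)}$, and the risk is at most $Cn^{-2/(d+4)}$.

For Theorem 2, the density bounds in Section 5 show that nearly isotropic bodies in $\mathbb R^d$ satisfy the hypothesis of Theorem 3(a) with $R=e^{Cd^2}$. So they have an $\varepsilon$-net in total variation with $\log N\le(C/\varepsilon)^{(d-1)/2}$. For uniform densities,
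$$d_{TV}=1-\frac{|K\cap K'|}{\max(|K|,|K'|)},\qquad d_H^2=1-\frac{|K\cap K'|}{\sqrt{|K||K'|}},$$
and hence $d_H^2\le d_{TV}\le2d_H^2$. Apply the second result with $\varepsilon$ a large constant multiple of $n^{-2/(d+1)}$. ∎

### The lower bound in Theorem 1

We use Assouad's method with randomly placed bumps that are allowed to overlap. Let $\gamma$ denote the standard Gaussian density and measure. Put $\delta=c_0n^{-2/(d+4)}$ for a small universal $c_0$, and
$$r=\sqrt{d\delta},\qquad p=\Big(\frac r{2\sqrt d+r}\Big)^d,\qquad N=\lfloor1/p\rfloor.$$
Choose $z_1,\dots,z_N$ independently and uniformly in $(2\sqrt d+r)B$. Define
$$b_i(x)=\tfrac12(r^2-|x-z_i|^2)_+,\qquad A_i=\{\delta/4\le b_i\le4\delta,\ b_l=0\text{ for all }l\ne i\}.$$
The sets $A_i$ are disjoint.

When $x-z_i$ is uniform in $rB$, the value $b_i(x)$ is distributed as $\frac{d\delta}2(1-Y^{2/d})\le\delta\log(1/Y)$, with $Y$ uniform on $[0,1]$. Its mean is at most $\delta$ and its second moment is at most $2\delta^2$. It lies in $[\delta/4,4\delta]$ with probability at least $(1-\frac1{2d})^{d/2}-\frac14\ge\frac14$.

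So each $x\in2\sqrt dB$ lies in $\bigcup_iA_i$ with probability at least $\frac14Np(1-p)^{N-1}\ge c$. Fix centers with $\sum_i\gamma(A_i)\ge c$. Since $(2\pi)^{-d/2}|rB|\le v:=(e\delta)^{d/2}$, we also have
$$\int b_i\,d\gamma\le\delta v,\qquad\int b_i^2\,d\gamma\le2\delta^2v.$$

For $\sigma\in\{0,1\}^N$ let $f_\sigma=Z_\sigma^{-1}\gamma\exp(-\max_i\sigma_ib_i)$, where $Z_\sigma$ normalizes. Each function $|x|^2/2+b_i$ is the maximum of $|x|^2/2$ and an affine function, so $f_\sigma$ is log-concave. Integrating over $\bigcup_iA_i$ shows that $c\le Z_\sigma\le1$.

Let $\sigma'$ arise from $\sigma$ by changing $\sigma_i$ from $0$ to $1$. Then
$$d_H^2(f_\sigma,f_{\sigma'})\le C\int b_i^2\,d\gamma\le C\delta^2v\le Cc_0^2/n.$$
For small $c_0$, the two $n$-sample laws are therefore within total variation $1/2$. Also $0\le Z_\sigma-Z_{\sigma'}\le\delta v$. On $A_i$ we thus have $f_\sigma\ge\gamma$ and
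$$f_{\sigma'}/f_\sigma\le e^{-\delta/4}(1+C\delta v)\le1-\delta/8.$$
Hence $\int_{A_i}|f_\sigma-f_{\sigma'}|\ge\delta\gamma(A_i)/8$, and every estimator satisfies
$$\mathbb E_\sigma\int_{A_i}|\hat f-f_\sigma|+\mathbb E_{\sigma'}\int_{A_i}|\hat f-f_{\sigma'}|\ge\frac{\delta\gamma(A_i)}{16}.$$
Averaging over $\sigma$ and summing over $i$ gives $\mathcal R_n(\mathcal F_d)\ge c\delta$. ∎
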